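\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{eg}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\sT}{\mathscr T}
\newcommand{\sX}{\mathscr X}
\newcommand{\tr}{\operatorname{tr}}

\title{On the ground state and its finite-size correction\\ for $\gl_N$ spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the periodic antiferromagnetic $\gl_N$ XXX spin chain of length $L$ divisible by $N$. We prove Sutherland's hypothesis that the ground state is described by real Bethe roots with consecutive quantum numbers, and we show that these roots are unique. We then prove that the ground state energy is $Le_N-\pi^2(N-1)/(3NL)+O(1/(L\log L))$, as predicted by conformal field theory with central charge $N-1$.
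\end{abstract}

\section{Introduction}
This paper concerns the antiferromagnetic XXX spin chain associated with $\gl_N$, also known as the $SU(N)$ Heisenberg chain. Once the eigenvalues of an integrable Hamiltonian are expressed through Bethe roots, two problems remain. One has to decide which roots give the ground state, and to find how its energy depends on the length of the chain.

Let $N\ge2$, $M\ge1$ and $L=NM$. The Hamiltonian acts on $(\C^N)^{\otimes L}$ by
\[
H=\sum_{s\in\Z/L\Z}P^{(s,s+1)},
\]
where $P$ is the flip. Denote its lowest eigenvalue by $E_0(L)$. Sutherland \cite{Su} computed the energy per site under the hypothesis that, in the ground state, the Bethe roots of all levels are real and have consecutive quantum numbers. His value is
\[
e_N=1-\frac2N\big(\psi(1)-\psi(1/N)\big),\qquad \psi=\Gamma'/\Gamma .
\]
Conformal field theory predicts the next term \cite{BCN,Af86}:
\begin{equation}\label{eq:cft}
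E_0(L)=Le_N-\frac{\pi v\,\mathsf c}{6L}+o(1/L).
\end{equation}
Here $v=2\pi/N$ is the velocity found in \cite{Su}, and $\mathsf c=N-1$ is the central charge of the $SU(N)$ Wess--Zumino--Witten model at level one \cite{Af88}.

Formula \eqref{eq:cft} has been derived from the Bethe ansatz several times, see \cite{WE,dV,Suz} and, for the method of nonlinear integral equations, \cite{KBP,DdV,ZJ}. These derivations assume the pattern of the roots and do not bound the remainder. For $N=2$, the ground state was identified by Yang and Yang \cite{YY}, and condensation of the roots is proved in \cite{Ko,DKKMT}. The asymptotic expansions of \cite{Ko} apply when the roots fill a bounded interval, which is not the case here. As far as we know, neither Sutherland's hypothesis nor \eqref{eq:cft} has been proved for $N\ge3$, and we know of no proof of \eqref{eq:cft} for $N=2$.

We now state the results precisely. Put $m_a=(N-a)M$, $\theta_n(x)=\pi^{-1}\arctan(2x/n)$, and $x^0_1=\dots=x^0_L=0$. We show that the system
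\[
\sum_{b=a\pm1}\sum_{k=1}^{m_b}\theta_1(x^a_j-x^b_k)-\sum_{k=1}^{m_a}\theta_2(x^a_j-x^a_k)=j-\frac{m_a+1}2,
\qquad 1\le a<N,\quad 1\le j\le m_a,
\]
has exactly one real solution, and that this solution describes the ground state, see Theorem \ref{thm:gs}. We then prove, for fixed $N$ and $L\to\infty$, that
\[
E_0(L)=Le_N-\frac{\pi^2(N-1)}{3NL}+O\Big(\frac1{L\log L}\Big),
\]
see Theorem \ref{thm:fs}. This is \eqref{eq:cft}.

Our starting point is the description in \cite{Lu} of the eigenvalues of all higher transfer matrices by one factorized difference operator. It is obtained there by a nested induction, in which the roots of the first level become the inhomogeneities of a chain of smaller rank. We need only the even case, which goes back to \cite{MTV06}, together with the theorem of \cite{MTV14} on the kernel of that operator. The adjoint of the first transfer matrix is a multiple of the $(N-1)$-st one, so it is the whole family that is closed under taking adjoints. We deduce that the real solutions we need are nondegenerate (Theorem \ref{thm:tech}). This replaces convexity of the Yang--Yang action, which is not available for the antiferromagnet. A nested induction on $N$ then gives uniqueness.

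To identify the ground state we deform the anisotropy and use the Perron--Frobenius theorem, as in \cite{YY}; see \cite{Go} for a related argument for the Hubbard chain. We pass possible turning points by following an algebraic curve, an idea taken from analytic bifurcation theory \cite{Da}. The higher transfer matrices are used once more to show that no root escapes to infinity. Finally, uniqueness implies that the roots minimize the action globally. This gives an $\mathrm L^2$ bound which is strong enough to justify a version, on the real axis, of the computation in \cite{DdV,ZJ}.

We do not treat excited states, lengths not divisible by $N$, or supersymmetric chains. In particular, it is the product $v\mathsf c$ that we determine. The true order of the remainder is expected to be $1/(L\log^3L)$, cf.\ \cite{WE}.

Here is the plan. Section \ref{sec:pre} fixes notation and states the results that we quote. The main results are formulated in Section \ref{sec:main}. Section \ref{sec:proof} identifies the ground state, and Section \ref{sec:fs} computes its energy.

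\section{Preliminaries}\label{sec:pre}
\subsection{Basics}
We write $\ii=\sqrt{-1}$ and $\hat f(k)=\int_\R f(x)e^{\ii kx}dx$. For $n=1,2$, let
\[
K_n(x)=\theta_n'(x)=\frac1{2\pi}\,\frac{n}{x^2+n^2/4}.
\]
Then $\hat K_n(k)=e^{-n|k|/2}$, $\theta_n(\pm\infty)=\pm\frac12$, and $(\ii x+\frac n2)/(\ii x-\frac n2)=-e^{2\pi\ii\theta_n(x)}$.

For functions of $u$, set $f^\pm(u)=f(u\pm\frac12)$, $(\tau f)(u)=f(u-1)$, and
\[
W(f_1,\dots,f_k)=\det\Big(f_r\big(u+\tfrac{k+1}2-s\big)\Big)_{r,s=1}^k .
\]
For polynomials of distinct degrees, $W$ has degree $\sum_r\deg f_r-\binom k2$. Its leading coefficient is a nonzero number times the product of the leading coefficients of the $f_r$. For any list $F$ of functions, we have the Jacobi identity
\begin{equation}\label{eq:jacobi}
W\big(W(F,f),W(F,g)\big)=W(F)\,W(F,f,g).
\end{equation}

\subsection{Bethe ansatz equation}
Fix integers $m_0\ge1$ and $m_1,\dots,m_{N-1}\ge0$, set $m_N=0$, and fix real \emph{inhomogeneities} $x^0_1,\dots,x^0_{m_0}$. For $\bm x=(x^a_j)$, $1\le a<N$, $1\le j\le m_a$, define
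\[
p_a(u)=\prod_{j=1}^{m_a}(u-\ii x^a_j),\qquad y_a(u)=p_a(u+a/2),\qquad 0\le a\le N.
\]
The \emph{Bethe ansatz equation} is
\begin{equation}\label{eq:bae}
p_{a-1}^+(s)\,p_{a+1}^+(s)\,p_a(s-1)+p_{a-1}^-(s)\,p_{a+1}^-(s)\,p_a(s+1)=0,\qquad s=\ii x^a_j .
\end{equation}
For real $\bm x$, introduce the counting functions
\[
Z_a(x)=\sum_{b=a\pm1}\sum_{k=1}^{m_b}\theta_1(x-x^b_k)-\sum_{k=1}^{m_a}\theta_2(x-x^a_k).
\]
Then \eqref{eq:bae} reads
\begin{equation}\label{eq:bae-exp}
e^{2\pi\ii Z_a(x^a_j)}=(-1)^{m_{a-1}+m_a+m_{a+1}+1}.
\end{equation}
A \emph{real solution} is a real $\bm x$ which satisfies \eqref{eq:bae-exp} and has $x^a_j\ne x^a_k$ for $a\ge1$, $j\ne k$. It is \emph{nondegenerate} if the map $\bm x\mapsto(Z_a(x^a_j))$ has invertible differential at $\bm x$.

By the \emph{standard data} we mean $m_a=(N-a)M$ and $x^0_j=0$. For these data $m_{a-1}+m_{a+1}=2m_a$, so every solution of
\begin{equation}\label{eq:gs}
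Z_a(x^a_j)=I^a_j,\qquad I^a_j=j-\frac{m_a+1}2,
\end{equation}
is a real solution.

\subsection{Higher transfer matrices}
Let $\bm b=(b_1,\dots,b_n)\in\C^n$, and let $V(\bm b)=(\C^N)^{\otimes n}$ with the monodromy matrix
\[
T(u)=\Big(1+\frac{P^{(0,n)}}{u-b_n}\Big)\cdots\Big(1+\frac{P^{(0,1)}}{u-b_1}\Big).
\]
Write $T^{(r)}$ for $T$ acting in the $r$-th of $k$ auxiliary spaces, and $\mathbb A$ for the antisymmetrizer of these spaces. The fusion relation
\begin{equation}\label{eq:fusion}
T^{(k)}(u)\cdots T^{(1)}(u-k+1)\,\mathbb A=\mathbb A\,T^{(1)}(u-k+1)\cdots T^{(k)}(u)
\end{equation}
defines an operator $T^{\wedge k}(u)$ on $\wedge^k\C^N\otimes V(\bm b)$. The \emph{transfer matrices} $\sT_k(u)=\tr_{\wedge^k\C^N}T^{\wedge k}(u)$ commute with each other and with $\gl_N$, and $\sT_N(u)$ is a scalar. Put $\cD=\sum_{k=0}^N(-1)^k\sT_k(u)\tau^k$. For $b_s=\ii x^0_s$, the eigenvalue of $\cD$ on a Bethe vector is \cite{MTV06,Lu}
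\begin{equation}\label{eq:factor}
\cD_{\bm x}=(1-\sX_1\tau)\cdots(1-\sX_N\tau),\qquad
\sX_a=\frac{y_{a-1}(u+1)\,y_a(u-1)}{y_{a-1}(u)\,y_a(u)} .
\end{equation}

Let $\la$ be a partition of $n$ with at most $N$ parts. Let $\Omega_\la$ be the set of spaces $X\subset\C[u]$ with a basis $F_1,\dots,F_N$ of degrees $\la_a+N-a$, $1\le a\le N$. It is an affine space, whose coordinates are the coefficients of the reduced echelon basis. Let $\cD_X$ be the operator $1+\sum_{k=1}^Nc_k(u)\tau^k$ that annihilates $X$. Let $\mathcal O_{\la,\bm b}$ be the algebra of functions on the subscheme of $\Omega_\la$ on which $\det(F_r(u-s))_{r,s=1}^N$ is proportional to $\prod_s(u-b_s)$.

\begin{thm}[{\cite[Theorem 6.3, Corollary 6.4]{MTV14}}]\label{thm:MTV}
Suppose that $b_r\ne b_s+1$ for all $r,s$. Then the space of singular vectors of weight $\la$ in $V(\bm b)$ is isomorphic to the regular representation of $\mathcal O_{\la,\bm b}$, in such a way that the coefficients of $\cD$ act as multiplication by the coefficients of $\cD_X$. The coefficients of their expansions in $u^{-1}$ generate $\mathcal O_{\la,\bm b}$.
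\end{thm}

\subsection{The anisotropic chain}\label{sec:aniso}
In this subsection the data are standard. For $\eta\in\R$, let $H_\eta=\sum_{s\in\Z/L\Z}h_\eta^{(s,s+1)}$ be the Hamiltonian of \cite{PS}, where
\[
h_\eta=\sum_{a\ne b}E_{ab}\otimes E_{ba}+\cosh\eta\sum_aE_{aa}\otimes E_{aa}+\sinh\eta\sum_{a\ne b}\operatorname{sgn}(a-b)\,E_{aa}\otimes E_{bb}.
\]
It is Hermitian, commutes with the cyclic shift $U$, and $H_0=H$. Let $\cW$ be the subspace of weight $(M,\dots,M)$. It has a basis of words in which each of the letters $1,\dots,N$ occurs $M$ times. Let $E_{\min}(\eta)$ be the lowest eigenvalue of $H_\eta$ on $\cW$. The next lemma is the argument of Lieb and Mattis \cite{LM}, cf.\ \cite{Ha}.

\begin{lem}\label{lem:PF}
The eigenvalue $E_{\min}(\eta)$ is simple on $\cW$ and real analytic in $\eta$. The shift $U$ acts on its eigenvector by $(-1)^{m_1}$. Moreover, $E_0(L)=E_{\min}(0)$ is a simple eigenvalue of $H$ on $(\C^N)^{\otimes L}$, and its eigenvector is $\mathfrak{sl}_N$-invariant.
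\end{lem}
\begin{proof}
Multiply each word by $(-1)^{\mathrm{inv}}$, where $\mathrm{inv}$ is its number of inversions. Rotating a word by one step changes this sign by $(-1)^{L-M}=(-1)^{m_1}$. Hence exchanging two different cyclically adjacent letters always reverses the sign. In the new basis, $H_\eta$ is an irreducible matrix with nonpositive off-diagonal entries, and $(-1)^{m_1}U$ is a permutation matrix. By the Perron--Frobenius theorem, $E_{\min}(\eta)$ is simple, hence analytic, and has an eigenvector with positive coordinates. This vector is fixed by $(-1)^{m_1}U$.

Every irreducible submodule of $(\C^N)^{\otimes L}$ meets $\cW$, so $E_0(L)=E_{\min}(0)$ and the corresponding eigenspace of $H$ is an irreducible module. The nonzero coordinates of the invariant vector in $(\wedge^N\C^N)^{\otimes M}$ all have the same sign in the new basis. So this vector is not orthogonal to the eigenspace, and the eigenspace is the trivial module.
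\end{proof}

For $\eta>0$, put $q=e^{-\eta}$ and
\[
K_{n,\eta}(x)=\frac\eta\pi\,\frac{\sinh n\eta}{\cosh n\eta-\cos2\eta x},\qquad \theta_{n,\eta}(x)=\int_0^xK_{n,\eta}.
\]
Then
\begin{equation}\label{eq:rational}
e^{2\pi\ii\theta_{n,\eta}(x)}=\frac{w-q^n}{1-q^nw},\qquad w=e^{2\ii\eta x}.
\end{equation}
Define $Z_{a,\eta}$ by using $\theta_{n,\eta}$ in place of $\theta_n$, and consider the system
\begin{equation}\label{eq:gs-eta}
Z_{a,\eta}(x^a_j)=I^a_j .
\end{equation}

\begin{thm}[\cite{BVV,TV,HLPRS}]\label{thm:trig}
Let $\bm x$ be a real solution of \eqref{eq:gs-eta} at which the Jacobian does not vanish, with the $x^a_j$ distinct modulo $\pi/\eta$ for each $a$. Then there is a nonzero vector in $\cW$ on which $H_\eta$ and $U$ (with a suitable orientation) act by
\[
E_\eta(\bm x)=L\cosh\eta-\frac{2\pi\sinh\eta}{\eta}\sum_{j=1}^{m_1}K_{1,\eta}(x^1_j)
\qquad\text{and}\qquad
\prod_{j=1}^{m_1}\big(-e^{2\pi\ii\theta_{1,\eta}(x^1_j)}\big).
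\]
\end{thm}
The vector is the nested Bethe vector, whose eigenvalues are computed in \cite{BVV}. It is nonzero by the norm formula \cite{TV,HLPRS}. That formula expresses its pairing with the dual Bethe vector as the Jacobian times explicit factors, which are finite and nonzero for roots as above.

\section{XXX spin chains}\label{sec:main}
\subsection{Main technical result}
\begin{thm}\label{thm:tech}
Let $\bm x$ be a real solution for arbitrary data, and put $b_s=\ii x^0_s$.
\begin{enumerate}
\item There is a nonzero singular vector in $V(\bm b)$ on which $\cD$ acts by $\cD_{\bm x}$. Its weight $\la$ satisfies $\la_{a+1}+\dots+\la_N\le m_a$ for $1\le a<N$.
\item If the sequence $m_0-m_1,\ m_1-m_2,\ \dots,\ m_{N-1}-m_N$ is weakly decreasing, then $\bm x$ is nondegenerate.
\end{enumerate}
\end{thm}
The proof is in Section \ref{sec:proof-tech}.

\begin{cor}\label{cor:energy}
If $m_0=L$ and all inhomogeneities vanish, then $H$ acts on the vector in Theorem \ref{thm:tech} by
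\[
E(\bm x)=L-\sum_{j=1}^{m_1}\frac1{(x^1_j)^2+1/4}.
\]
\end{cor}
\begin{proof}
The operator $H$ is the logarithmic derivative of $u^L\sT_1(u)$ at $u=0$. The roots of $y_a$ have real part $-a/2$, so $\sX_2,\dots,\sX_N$ are regular at $u=0$. Thus the eigenvalue of $u^L\sT_1(u)$ is $(u+1)^Ly_1(u-1)/y_1(u)+O(u^L)$. Since $L\ge2$, the formula follows.
\end{proof}

\subsection{Main results for the ground state}
\begin{thm}\label{thm:gs}
Let the data be standard.
\begin{enumerate}
\item System \eqref{eq:gs} has exactly one real solution $\bm x$.
\item We have $E_0(L)=E(\bm x)$, and $\cD$ acts on the ground state of $H$ by $\cD_{\bm x}$.
\end{enumerate}
\end{thm}
The two parts are proved in Sections \ref{sec:unique} and \ref{sec:ident}.

\begin{eg}
For $N=L=3$, the solution is $x^1_2=-x^1_1=1/(2\sqrt3)$, $x^2_1=0$. It gives $E(\bm x)=-3$, the eigenvalue of $H$ on $\wedge^3\C^3$.
\end{eg}

For $1\le a<N$, Sutherland's densities are
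\[
\rho_a(x)=\frac1N\,\frac{\sin(\pi a/N)}{\cosh(2\pi x/N)-\cos(\pi a/N)},\qquad
\hat\rho_a(k)=\frac{\sinh((N-a)k/2)}{\sinh(Nk/2)} .
\]
Set $\nu_a(x)=\#\{j:x^a_j\le x\}$ and $\bar\nu_a(x)=L\int_{-\infty}^x\rho_a$.

\begin{thm}\label{thm:fs}
Fix $N\ge2$ and let $L\to\infty$ through multiples of $N$. Then the roots of the ground state satisfy $\sup_x|\nu_a(x)-\bar\nu_a(x)|=O(\sqrt{\log L})$, and
\[
E_0(L)=Le_N-\frac{\pi^2(N-1)}{3NL}+O\Big(\frac1{L\log L}\Big).
\]
\end{thm}
Section \ref{sec:fs} contains the proof.

\section{Identification of the ground state}\label{sec:proof}
\subsection{Adjoints of transfer matrices}
The following property is known, cf.\ \cite{MTV12}. We include a proof.

\begin{lem}\label{lem:normal}
If all $b_s$ are purely imaginary, then the algebras $\mathcal O_{\la,\bm b}$ are reduced.
\end{lem}
\begin{proof}
Let $*$ denote the Hermitian adjoint, let $u$ be generic, and write $\propto$ for equality up to a nonzero scalar. Since $P^2=1$ and $\bar b_s=-b_s$, we have $T(u)^*\propto T(-\bar u)^{-1}$. Taking the adjoint of the right side of \eqref{eq:fusion}, and reversing the order of the auxiliary spaces, gives
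\[
T^{\wedge k}(u)^*\propto T^{\wedge k}(k-1-\bar u)^{-1}.
\]
Let $\omega$ span $\wedge^N\C^N\subset\wedge^k\C^N\otimes\wedge^{N-k}\C^N$. Then $T^{\wedge k}(u)\,T^{\wedge(N-k)}(u-k)\,\omega=\sT_N(u)\,\omega$, where the two operators act in the two different auxiliary factors. Multiply by $T^{\wedge k}(u)^{-1}$ and take the scalar product with $\omega$. Up to a common constant, this produces the trace in either factor, so
\[
\sT_{N-k}(u-k)=\sT_N(u)\,\tr T^{\wedge k}(u)^{-1}.
\]
Hence $\sT_k(u)^*\propto\sT_{N-k}(-\bar u-1)$. The commutative algebra generated by the transfer matrices is therefore closed under $*$, and has no nonzero nilpotent elements. Now apply Theorem \ref{thm:MTV}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tech}}\label{sec:proof-tech}
Over $\C$, the next lemma belongs to \cite{MV}. We also need it over the dual numbers.

\begin{lem}\label{lem:kernel}
Let $R=\C$ or $R=\C[\epsilon]/(\epsilon^2)$. Suppose that $x^a_j\in R$ satisfy \eqref{eq:bae} and reduce modulo $\epsilon$ to a real solution. Then there are $f_1,\dots,f_N\in R[u]$ with $W(f_1,\dots,f_k)=p_{N-k}$ for $1\le k\le N$.
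\end{lem}
\begin{proof}
Take $f_1=p_{N-1}$. Suppose that $f_1,\dots,f_k$ are constructed and $k<N$. Put $a=N-k$ and $p=p_a$. Let $g_r$ be the Wronskian of $f_1,\dots,f_k$ with $f_r$ omitted, so that $g_k=p_{a+1}$. By \eqref{eq:jacobi}, $p$ divides $W(g_r,g_k)$. Thus at each root $s=\ii x^a_j$ of $p$,
\[
g_r^+(s)\,p_{a+1}^-(s)=g_r^-(s)\,p_{a+1}^+(s).
\]
The values $p_{a+1}^\pm(s)$, $p(s\pm1)$ and $p'(s)$ are units of $R$. The rational function $h_r=p_{a-1}g_r/(p^+p^-)$ has at most simple poles at the points $s\pm\frac12$. By the last equality and \eqref{eq:bae}, its residues at $s+\frac12$ and $s-\frac12$ add up to zero. Therefore $h_r=c_r^+-c_r^-$ for some $c_r\in p^{-1}R[u]$.

Expansion of a determinant along a column gives
\begin{equation}\label{eq:expand}
\sum_{r=1}^k(-1)^rg_r(u)\,f_r\big(u+\tfrac k2-l\big)=
\begin{cases}-p^+(u),&l=0,\\ 0,&1\le l<k.\end{cases}
\end{equation}
It follows that $F(u)=\sum_r(-1)^rc_r(u+t)f_r(u)$ is the same function for all $t=-\frac{k-1}2,-\frac{k-3}2,\dots,\frac{k-1}2$. If $k\ge2$, then $F$ has the two coprime denominators $p(u+t)$ and $p(u+t+1)$, so it is a polynomial. If $k=1$, then $F=-c_1p$ is also a polynomial.

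In the determinant $W(f_1,\dots,f_k,F)$, subtract from the last row the other rows with coefficients $(-1)^rc_r^-(u)$. Only the entry with argument $u+\frac k2$ survives, and it equals $-p_{a-1}/p^-$ by \eqref{eq:expand}. The complementary minor is $p^-$. So $f_{k+1}=\pm F$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
(1) Apply Lemma \ref{lem:kernel} with $R=\C$ and put $F_r(u)=f_r(u+\frac{N+1}2)$. Then
\[
\det(F_r(u-s))_{r,s=1}^k=y_{N-k}(u).
\]
Let $\cD_k=1+\dots+(-1)^kt_k(u)\tau^k$ annihilate $F_1,\dots,F_k$. Cramer's rule gives $t_k(u)=y_{N-k}(u+1)/y_{N-k}(u)$. Since $\cD_{k-1}$ is a right factor of $\cD_k$, comparing the last coefficients yields $\cD_k=(1-\sX_{N-k+1}\tau)\cD_{k-1}$. Hence $\cD_X=\cD_{\bm x}$ for $X=\operatorname{span}(F_1,\dots,F_N)$.

The space $X$ lies in some $\Omega_\la$ and is a point of $\operatorname{Spec}\mathcal O_{\la,\bm b}$. Theorem \ref{thm:MTV} provides the singular vector. The Wronskian of any $(N-a)$-dimensional subspace of $X$ has degree at least $\la_{a+1}+\dots+\la_N$, which proves the inequality.

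(2) Put $\la_a=m_{a-1}-m_a$. Let $\bm\xi$ be in the kernel of the differential. Then $\bm x+\epsilon\bm\xi$ satisfies \eqref{eq:bae} over $R=\C[\epsilon]/(\epsilon^2)$, and Lemma \ref{lem:kernel} applies.

We claim that $f_k$ can be chosen of degree $\la_{N-k+1}+k-1$, with invertible leading coefficient. Suppose this holds for $f_1,\dots,f_{k-1}$. Subtracting their multiples, we may assume that $f_k$ contains none of their leading monomials. The leading coefficient of $W(f_1,\dots,f_k)$ is then a unit times that of $f_k$. As this Wronskian is monic of degree $m_{N-k}$, the claim follows.

These degrees increase with $k$, because $\la$ is a partition. So $F_1,\dots,F_N$ define an $R$-point of $\operatorname{Spec}\mathcal O_{\la,\bm b}$. This scheme is finite, and it is reduced by Lemma \ref{lem:normal}. Hence the echelon basis does not depend on $\epsilon$. Each $y_{N-k}$ is proportional to the determinant formed from the $k$ lowest elements of that basis, so it does not depend on $\epsilon$ either. Its roots are simple, and therefore $\bm\xi=0$.
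\end{proof}

\subsection{Uniqueness}\label{sec:unique}
We prove Theorem \ref{thm:gs}(1) by induction on $N$, the system being empty for $N=1$. For $k\in\Z_{\ge0}$ and $r\in[0,\infty]$, let $\Sigma(k,r)$ be the system \eqref{eq:gs} with the function
\[
k\big(\theta_1(x-r)+\theta_1(x+r)\big)
\]
added to $Z_1$. For $r=\infty$ this function is zero, and we recover \eqref{eq:gs}. For $r<\infty$, we have added $k$ inhomogeneities at each of the points $\pm r$. This does not change the right side of \eqref{eq:bae-exp}, and the sequence in Theorem \ref{thm:tech}(2) becomes $(M+2k,M,\dots,M)$. So all solutions of all the systems $\Sigma(k,r)$ are nondegenerate.

\begin{lem}\label{lem:bound}
The solutions of $\Sigma(k,r)$ are bounded uniformly in $k$ and $r$.
\end{lem}
\begin{proof}
Suppose not, and take an unbounded sequence of solutions along which every $x^a_j$ has a limit in $[-\infty,\infty]$. The systems are invariant under $x^a_j\mapsto-x^a_{m_a+1-j}$, so we may assume that some roots tend to $+\infty$. Let $k_a$ be their number on level $a$, and put $k_0=k_N=0$.

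Add up the equations for these roots. The terms involving two of them cancel, since $\theta_n$ is odd. The added function is nonnegative for $x\ge0$. Every other $\theta_n$ tends to $\frac12$. The sum of $k_a$ of the numbers $I^a_j$ is at most $k_a(m_a-k_a)/2$. Hence
\[
\sum_ak_a\big((m_{a-1}-k_{a-1})+(m_{a+1}-k_{a+1})-(m_a-k_a)\big)\le\sum_ak_a(m_a-k_a).
\]
This says that $\sum_ak_a(2k_a-k_{a-1}-k_{a+1})\le0$, which is impossible because the Cartan matrix is positive definite.
\end{proof}

The equations and their $\bm x$-derivatives are continuous on $[0,\infty]\times\R^{m_1+\dots+m_{N-1}}$. By nondegeneracy and Lemma \ref{lem:bound}, the number of solutions of $\Sigma(k,r)$ is finite and independent of $r$. It remains to show that $\Sigma(k,0)$ has one solution when $k$ is large.

Multiply its equations of level one by $\delta=1/(L+2k)$. They become $\theta_1(x^1_j)+\delta\Phi_j(\bm x)=0$, with smooth functions $\Phi_j$ independent of $k$. At $\delta=0$ they say that all $x^1_j$ vanish. The other equations then form the system \eqref{eq:gs} for $\gl_{N-1}$ with $(N-1)M$ sites. By induction this system has one solution, which is nondegenerate. The full Jacobian matrix at $\delta=0$ is block triangular and invertible. Lemma \ref{lem:bound} and the implicit function theorem give exactly one solution for small $\delta$. \qed

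\subsection{Proof of Theorem \ref{thm:gs}(2)}\label{sec:ident}
\emph{Step 1: large anisotropy.} In the variable $\varphi=\eta x/\pi$, the function $\theta_{n,\eta}-\varphi$ and its derivative are $O(e^{-\eta})$ uniformly on $\R$. So \eqref{eq:gs-eta} is a uniformly $C^1$-small perturbation of the linear system
\[
m_a\varphi^a_j+\Phi_a-\Phi_{a-1}-\Phi_{a+1}=I^a_j,\qquad \Phi_a=\sum_j\varphi^a_j,\quad\Phi_0=\Phi_N=0.
\]
Summing over $j$ gives $2\Phi_a=\Phi_{a-1}+\Phi_{a+1}$. Thus the linear system is invertible, with the solution $\varphi^a_j=I^a_j/m_a\in(-\frac12,\frac12)$. By the contraction principle, for large $\eta$ the system \eqref{eq:gs-eta} has exactly one real solution $\bm x(\eta)$. It is analytic in $\eta$, satisfies the assumptions of Theorem \ref{thm:trig}, and
\begin{equation}\label{eq:sym}
x^a_{m_a+1-j}=-x^a_j,\qquad |x^a_j|<\frac{\pi}{2\eta}.
\end{equation}
By this symmetry, $U$ acts on the vector in Theorem \ref{thm:trig} by $(-1)^{m_1}$. Also, $E_\eta(\bm x(\eta))/\cosh\eta\to L-2m_1$ as $\eta\to\infty$.

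The operator $H_\eta/\cosh\eta$ tends to the diagonal operator which multiplies a word by $L$ minus twice its number of cyclic ascents. The letter $N$ never starts an ascent. So a word in $\cW$ has at most $L-M=m_1$ ascents, with equality only for the $N$ rotations of $(12\dots N)^M$. On their span, $U$ has simple spectrum. Hence on the subspace of $\cW$ where $U=(-1)^{m_1}$, only the lowest eigenvalue of $H_\eta/\cosh\eta$ tends to $L-2m_1$. By Lemma \ref{lem:PF}, for large $\eta$ we get
\begin{equation}\label{eq:identity}
E_\eta(\bm x)=E_{\min}(\eta).
\end{equation}

\emph{Step 2: continuation.} Put $w^a_j=e^{2\ii\eta x^a_j(\eta)}$. By \eqref{eq:rational}, these numbers form a nondegenerate solution of a system that is rational in $q$ and $w$. So they are algebraic functions of $q$ on an interval $(0,q_0)$. The real functions $q$, $\operatorname{Re}w^a_j$, $\operatorname{Im}w^a_j$ generate the function field of a smooth projective real curve $\mathcal C$. The set $\mathcal C(\R)$ is a disjoint union of analytic circles. The map $(q,w)$ is injective on it outside a finite set, and $|w^a_j|=1$ everywhere on it. Our family of solutions lifts to an arc in $\mathcal C(\R)$.

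Let $\gamma$ be the component of $\{0<q<1\}\subset\mathcal C(\R)$ that contains this arc. Since $q\to0$ along the arc, $\gamma$ is an open interval and the arc is one of its ends. The functions $\eta$ and $x^a_j$ extend analytically to $\gamma$. Equations \eqref{eq:gs-eta}, \eqref{eq:identity} and the equalities in \eqref{eq:sym} are identities between real analytic functions, so they hold on all of $\gamma$.

The inequalities in \eqref{eq:sym} persist as well. Indeed, $\theta_{n,\eta}(\frac\pi{2\eta}+x)+\theta_{n,\eta}(\frac\pi{2\eta}-x)=1$, so by symmetry $Z_{a,\eta}(\pm\frac\pi{2\eta})=\pm m_a/2$. This value is not one of the $I^a_j$.

At the other end of $\gamma$, $q$ tends to $0$ or to $1$. In the first case, the uniqueness in Step 1 would show that the two ends have the same image under $(q,w)$, contrary to injectivity. So $q\to1$, that is, $\eta\to0$.

\emph{Step 3: the isotropic limit.} Choose points of $\gamma$ with $\eta\to0$ along which every $x^a_j$ converges in $[-\infty,\infty]$. Let $\bm x'$ consist of the finite limits, and let $m'_a$ be their number on level $a$. The other roots escape in pairs $\pm x$, so $m_a-m'_a$ is even.

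For $\eta\le1$ and $|x|\le3\pi/(4\eta)$, the function $(1+x^2)K_{n,\eta}(x)$ is bounded by an absolute constant. By \eqref{eq:sym}, an escaping pair therefore contributes $o(1)$ to $E_\eta$, and $o(1)$ to $Z_{a,\eta}$ on bounded sets. Also, $K_{n,\eta}\to K_n$ locally uniformly. So the counting functions of $\bm x'$ take the distinct values $I^a_j$ at the finite limits. Thus $\bm x'$ is a real solution for the data $L,m'_1,\dots,m'_{N-1}$ with zero inhomogeneities. By \eqref{eq:identity}, $E(\bm x')=E_0(L)$.

Theorem \ref{thm:tech}(1) and Corollary \ref{cor:energy} give a singular vector of some weight $\la$ with energy $E_0(L)$. By Lemma \ref{lem:PF}, it is the ground state and $\la=(M,\dots,M)$. The inequality in Theorem \ref{thm:tech}(1) now reads $m_a\le m'_a$. So no root escapes, $\bm x'$ is the solution of \eqref{eq:gs}, and $\cD$ acts on the ground state by $\cD_{\bm x'}$. \qed

\section{The finite-size correction}\label{sec:fs}
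In this section the data are standard and $L$ is large. We write $v=2\pi/N$, and $C,c$ denote positive constants that depend only on $N$.

\subsection{A variational principle}
Define a self-adjoint operator on $\mathrm L^2(\R)^{N-1}$ by
\[
(\cA f)_a=f_a+K_2*f_a-K_1*(f_{a-1}+f_{a+1}),\qquad f_0=f_N=0.
\]
Its symbol $\hat\cA(k)$ is a real symmetric matrix with eigenvalues $|1-e^{\pi\ii l/N}e^{-|k|/2}|^2$, $1\le l<N$. Hence $\sin^2(\pi/N)\le\cA\le4$. The formula for $\hat\rho_a$ shows that $\int\rho_a=m_a/L$ and
\begin{equation}\label{eq:Arho}
\cA\rho=(K_1,0,\dots,0).
\end{equation}

For any real $\bm x$, set
\[
z_a=Z_a+m_a/2,\qquad d_a=\nu_a-\bar\nu_a,\qquad S_a=\nu_a-z_a .
\]
With $\nu_0=L\cdot1_{[0,\infty)}$ and $\nu_N=0$, we have $z_a=K_1*(\nu_{a-1}+\nu_{a+1})-K_2*\nu_a$. Integrating \eqref{eq:Arho} from $-\infty$ then gives $S=\cA d$. System \eqref{eq:gs} reads $z_a(x^a_j)=j-\frac12$.

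\begin{lem}\label{lem:L2}
The solution of \eqref{eq:gs} satisfies $x^a_1<\dots<x^a_{m_a}$ and $\|S\|_2^2\le C\log L$.
\end{lem}
\begin{proof}
Consider $\mathcal Y(\bm x)=\frac12\langle d,\cA d\rangle$ on the set of $\bm x$ with $x^a_1\le\dots\le x^a_{m_a}$. This is a form of the Yang--Yang action. It is continuous and tends to infinity with $\max|x^a_j|$, so it attains its minimum.

At a minimizer, let $x^a_j=\dots=x^a_l=x$ be a maximal block of equal roots. Moving $x^a_l$ to the right by $\delta$ subtracts $1_{[x,x+\delta)}$ from $d_a$, and changes $\mathcal Y$ by $\delta(z_a(x)-l+\frac12)+o(\delta)$. Moving $x^a_j$ to the left by $\delta$ changes it by $\delta(j-\frac12-z_a(x))+o(\delta)$. Hence $l-\frac12\le z_a(x)\le j-\frac12$. So $j=l$, and the minimizer solves \eqref{eq:gs}. By Theorem \ref{thm:gs}(1), it is the only solution.

Compare it with the configuration defined by $\bar\nu_a(x^a_j)=j-\frac12$. For that configuration $|d_a(x)|\le\min(\frac12,CLe^{-v|x|})$, so $\mathcal Y\le C\log L$. The bounds on $\cA$ finish the proof.
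\end{proof}

From now on, $\bm x$ is the solution of \eqref{eq:gs}. Let $G$ be the matrix function with $\hat G(k)=\hat\cA(k)^{-1}-1$. It is even and symmetric. The entries of $\hat G$ are rational functions of $e^{-|k|/2}$ which are regular on $[0,1]$ and vanish at $0$. So all derivatives of $G$ are in $\mathrm L^2$. The functions $k\hat G$ and $k^2\hat G$ are of class $C^1$ and smooth on each closed half-line. Integrating by parts three times gives
\begin{equation}\label{eq:G}
|G'(x)|+|G''(x)|\le C(1+|x|)^{-3}.
\end{equation}
From $d=S+G*S$ we obtain the integral equation of \cite{DdV,ZJ}, now with a bound from Lemma \ref{lem:L2}:
\begin{equation}\label{eq:ddv}
z_a=\bar\nu_a+Y_a,\qquad Y=G*S,\qquad \sup_x|Y_a^{(r)}(x)|\le C\sqrt{\log L}\quad(0\le r\le3).
\end{equation}
In particular, $|\bar\nu_a(x^a_j)-j+\frac12|\le C\sqrt{\log L}$. Since $\nu_a$ and $\bar\nu_a$ are monotone with the same limits at $\pm\infty$, the first assertion of Theorem \ref{thm:fs} follows.

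\subsection{Oscillation in the bulk}
Define $\ell$ by $e^{v\ell}=L^{3/4}$, and let $J=[-\ell,\ell]$. We have $ce^{-v|x|}\le\rho_a\le Ce^{-v|x|}$ and $|\rho_a'|+|\rho_a''|\le C\rho_a$. By \eqref{eq:ddv}, for $|x|\le\ell+1$,
\begin{equation}\label{eq:zprime}
z_a'\ge cLe^{-v|x|}\ge cL^{1/4},\qquad |z_a''|+|z_a'''|\le Cz_a' .
\end{equation}
Let $\sigma(z)=\lfloor z+\frac12\rfloor-z$ and $\sigma_1=\frac1{24}-\frac12\sigma^2$. Both functions are $1$-periodic with mean zero, and $\sigma_1$ is a primitive of $\sigma$.

\begin{lem}\label{lem:osc}
On $J$ we have $S_a=\sigma(z_a)$. Moreover, for $f\in C^1(J)$ and $\chi=\sigma$ or $\chi=\sigma_1$,
\begin{equation}\label{eq:osc}
\Big|\int_Jf\,\chi(z_a)\,dx\Big|\le C\log L\cdot\sup_J\frac{|f|+|f'|}{z_a'} .
\end{equation}
\end{lem}
\begin{proof}
Suppose that $x\in J$ and $z_a(x)=j-\frac12$ with $j\in\Z$. Both $\bar\nu_a(x)$ and $m_a-\bar\nu_a(x)$ are at least $cL^{1/4}$, so $1\le j\le m_a$ by \eqref{eq:ddv}. Also by \eqref{eq:ddv}, $|\bar\nu_a(x^a_j)-\bar\nu_a(x)|\le C\sqrt{\log L}$. The function $\bar\nu_a$ increases by at least $cL^{1/4}$ on each of $[-\ell-1,-\ell]$ and $[\ell,\ell+1]$, so $|x^a_j|\le\ell+1$. Since $z_a$ is strictly increasing on $[-\ell-1,\ell+1]$, we get $x=x^a_j$.

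Thus $\nu_a$ and $\lfloor z_a+\frac12\rfloor$ have the same jumps in $J$ and agree at these jumps. This proves the first claim. For the second, write $f\chi(z_a)=(f/z_a')\,(\Xi(z_a))'$, where $\Xi$ is a periodic primitive of $\chi$. Then integrate by parts and use \eqref{eq:zprime}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fs}}
By Parseval's identity,
\[
2\pi\int K_1\rho_1=2\int_0^\infty\frac{e^{-k}-e^{-Nk}}{1-e^{-Nk}}\,dk=1-e_N .
\]
Theorem \ref{thm:gs} gives $E_0(L)=L-2\pi\sum_jK_1(x^1_j)$. Using $d=\cA^{-1}S$ and \eqref{eq:Arho}, we find
\begin{equation}\label{eq:exact}
E_0(L)-Le_N=2\pi\int K_1'\,d_1\,dx=2\pi\sum_a\int\rho_a'S_a\,dx .
\end{equation}

Fix a smooth function $\phi$ with $\phi(x)=\operatorname{sgn}x$ for $|x|\ge1$, and put $g_a=\rho_a'+v\phi\rho_a$. Then $g_a$ and its first two derivatives are $O(e^{-2v|x|})$. Since $L\rho_a=z_a'-Y_a'$, we have
\begin{equation}\label{eq:three}
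L\sum_a\int\rho_a'S_a=-v\sum_a\int\phi\,S_az_a'+L\sum_a\int g_aS_a+v\sum_a\int\phi\,S_aY_a' .
\end{equation}
We treat the three terms in turn.

\emph{The first term.} At each root, $S_a$ jumps from $-\frac12$ to $\frac12$. So $B_a=\frac1{24}-\frac12S_a^2$ is continuous on $\R$, and $B_a'=S_az_a'$ between the roots. Also $B_a(\pm\infty)=\frac1{24}$, because $S_a(\pm\infty)=0$. On the support of $\phi'$ we have $B_a=\sigma_1(z_a)$. By \eqref{eq:osc},
\[
\int\phi\,S_az_a'=\frac1{12}-\int\phi'\sigma_1(z_a)=\frac1{12}+O\Big(\frac{\log L}L\Big).
\]

\emph{The second term.} By the Cauchy--Schwarz inequality and Lemma \ref{lem:L2}, the contribution of $\R\setminus J$ is $O(Le^{-2v\ell}\sqrt{\log L})=O(L^{-1/2}\sqrt{\log L})$. On $J$,
\[
L\int_Jg_a\,\sigma(z_a)=\Big[\frac{Lg_a}{z_a'}\,\sigma_1(z_a)\Big]_{-\ell}^{\ell}-\int_Jf\,\sigma_1(z_a),\qquad f=\Big(\frac{Lg_a}{z_a'}\Big)' .
\]
By \eqref{eq:zprime}, the boundary term is $O(L^{-3/4})$, and $|f|+|f'|\le Ce^{-v|x|}$. So the last integral is $O(L^{-1}\log L)$ by \eqref{eq:osc}.

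\emph{The third term.} The matrix $G'$ is symmetric, odd and integrable. Hence
\[
\sum_a\int\phi\,S_aY_a'=\frac12\sum_{a,b}\iint\Gamma_{ab}(x,y)\,S_a(x)S_b(y)\,dx\,dy,\qquad
\Gamma_{ab}=\big(\phi(x)-\phi(y)\big)G'_{ab}(x-y).
\]
The kernel vanishes when $x,y\ge1$ and when $x,y\le-1$. At all other points $|x-y|\ge|x|+|y|-2$. By \eqref{eq:G}, $\Gamma_{ab}$ and its first derivatives are therefore $O((1+|x|+|y|)^{-3})$.

For fixed $y$, \eqref{eq:zprime} and \eqref{eq:osc} give
\[
\Big|\int_J\Gamma_{ab}(x,y)S_a(x)\,dx\Big|\le CL^{-1/4}\log L\cdot(1+|y|)^{-3}.
\]
So the region $x\in J$ contributes $O(L^{-1/4}\log^{3/2}L)$. The same argument applies to the region $y\in J$, $x\notin J$. On the region $x,y\notin J$, the $\mathrm L^2$ norm of $\Gamma_{ab}$ is $O(\ell^{-2})$. Its contribution is thus $O(\ell^{-2}\|S\|_2^2)=O(1/\log L)$.

Altogether, \eqref{eq:three} equals $-v(N-1)/12+O(1/\log L)$. Substituting this in \eqref{eq:exact} gives
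\[
E_0(L)-Le_N=-\frac{\pi v(N-1)}{6L}+O\Big(\frac1{L\log L}\Big),
\]
and $v=2\pi/N$ completes the proof. \qed

\end{document}
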